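\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\FC}{\mathscr{FC}^\infty_b}
\newcommand{\eps}{\varepsilon}
\newcommand{\gen}[1]{\langle #1\rangle}
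\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[The Dirichlet form of the dynamical $\Phi^4_3$ model]{On the domain of the Dirichlet form of the dynamical $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be the $\Phi^4_3$ measure on the three-dimensional torus and let $H=L^2(\TT^3)$. We prove, for every coupling constant and every mass, that the Dirichlet form of the dynamical $\Phi^4_3$ model is the closure of the quadratic form
\[F\mapsto\frac12\int|\nabla_HF|_H^2\,d\mu\]
defined on smooth cylindrical functions. Hence the solution of the singular stochastic quantization equation coincides with the diffusion constructed from $\mu$ by the theory of Dirichlet forms. This answers a question of R.~Zhu and X.~Zhu. The result follows from a general criterion which needs no integration by parts formula for $\mu$. Its proof penalizes the law of the noise by means of the distance along the Cameron--Martin space.
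\end{abstract}

\maketitle

\section{Introduction}

Let $\TT^3=(\R/\mathbb Z)^3$ and let $H=L^2(\TT^3)$, with inner product $\gen{\cdot,\cdot}$ and norm $|\cdot|_H$. We write $\cT$ for the space of real trigonometric polynomials and $X$ for its closure in the H\"older--Besov space $\cC^{-0.51}$. The exponent is just a convenient number slightly below $-1/2$. The open ball of $X$ with center $0$ and radius $R$ is $B_R$, and $A:=\Delta-1$.

For $\lambda>0$ and $m\in\R$, the dynamical $\Phi^4_3$ model is the $X$-valued Markov process which solves the renormalized equation
\begin{equation}\label{sqe}
d\Phi=\big(A\Phi-\lambda\Phi^3+(m+\infty)\Phi\big)\,dt+d\omega,
\end{equation}
where $\omega$ is a cylindrical Wiener process on $H$ (see \cite{Hai14,CC18,MW17} and Section \ref{known}). It has a unique invariant probability measure $\mu$, the $\Phi^4_3$ measure. Its transition semigroup $P_t$ is symmetric in $L^2(X,\mu)$, so it has a self-adjoint generator $L$ and a Dirichlet form $(\cE,D(\cE))$. Our purpose is to determine $D(\cE)$. Since \eqref{sqe} is formally a gradient system, the candidate is the Sobolev space $W^{1,2}(X,\mu)$ obtained by closing the form
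\begin{equation}\label{form}
F\mapsto\frac12\int_X|\nabla_HF|_H^2\,d\mu,\qquad F\in\FC,
\end{equation}
where $\FC$ is the space of smooth cylindrical functions (see Section \ref{prelim}).

In two dimensions the problem is well understood. Albeverio and R\"ockner \cite{AR91} constructed a weak solution from the closure of \eqref{form}, and this was identified with the strong solution in \cite{RZZ17}. Cylindrical functions are even a core for the generator, both on the torus \cite{DD20} and on the plane \cite{Nag26}. All these results rest on the integration by parts formula for $\mu$ along smooth directions. In three dimensions there is no such formula (see \cite{ALZ06} and Remark \ref{nocore}), since $\mu$ is singular with respect to its translates by nonzero smooth functions \cite{Hai26}.

The closest result in three dimensions is due to R.~Zhu and X.~Zhu \cite{ZZ18}. For small $\lambda$ they proved that $\cE$ extends \eqref{form}. It follows that \eqref{form} is closable, that $W^{1,2}(X,\mu)\subseteq D(\cE)$, and that the closure defines a second $\mu$-symmetric diffusion. In \cite[Remark 1.7]{ZZ18} they asked whether this diffusion is the solution of \eqref{sqe}, that is, whether the two domains are equal. To our knowledge the question has remained open. We show that the answer is positive, without any restriction on $\lambda$.

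The proof uses only three properties of the model, which we list as hypotheses on a general Markov semigroup $P_t$ on $X$. For $t\in(0,1]$ let $\PP_t$ be the law of $\omega$ on the space $\cW_t$ of continuous paths $[0,t]\to H^{-2}(\TT^3)$ starting at $0$, and let $\cH_t=L^2(0,t;H)$, with norm $\|\cdot\|$. For $g\in\cH_t$ we write $\omega+g$ for the path $\omega+\int_0^\cdot g_s\,ds$. In this way $\cH_t$ is the Cameron--Martin space of $\PP_t$.

\begin{hyp}\label{H1}
$P_t$ is the transition semigroup of a Markov process with continuous paths in $X$, which can be started from every point. It maps $C_b(X)$ into itself, and it is symmetric with respect to a probability measure $\mu$. There is a Borel map $\Phi:[0,1]\times X\times\cW_1\to X$ such that $\Phi_t(x,\omega)$ depends on $\omega$ only through $\omega|_{[0,t]}$, and
\[P_tu(x)=\int_{\cW_t}u(\Phi_t(x,\omega))\,d\PP_t(\omega)\]
for all $t\in(0,1]$, $x\in X$ and bounded Borel $u$.
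\end{hyp}

The second hypothesis provides cutoff functions. Let $\cT_N\subseteq\cT$ consist of the polynomials with frequencies in $[-N,N]^3$, and let $\nabla_N$ be the gradient in $\cT_N$ for the inner product of $H$. Let $\Pi_N:X\to\cT_N$ be the convolution with the Fej\'er kernel.

\begin{hyp}\label{H2}
There is $G:\cT\to[0,+\infty)$, of class $C^1$ on every $\cT_N$, whose sublevel sets are bounded in $X$, and such that
\[M_G:=\sup_N\int_X\big(G+|\nabla_NG|_H^2\big)(\Pi_Nx)\,d\mu(x)<+\infty.\]
\end{hyp}

The last hypothesis takes the place of convexity of the potential.

\begin{defn}\label{regular}
Let $R,\eps>0$. A path $\omega\in\cW_t$ is \emph{$(R,\eps)$-regular} if the following holds for every $x\in B_R$ and every $g_0\in\cH_t$ with $\|g_0\|<1$. For $h\in\cT$, $g\in\cH_t$ and $s\in[0,t]$ the derivative
\[J_s(h,g):=\frac d{dr}\Phi_s(x+rh,\omega+g_0+rg)\Big|_{r=0}\]
exists in $X$, the map $(h,g)\mapsto J(h,g)$ is linear with values in $C([0,t];H)$, and
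\begin{gather}
|J_s(h,g)-e^{sA}h|_H\le\eps|h|_H+(1+\eps)\sqrt t\,\|g\|,\label{J1}\\
J_t(h,0)=J_t\big(0,t^{-1}J(h,0)\big).\label{J2}
\end{gather}
\end{defn}

\begin{hyp}\label{H3}
For every $R,\eps>0$ there are compact sets $K_t\subseteq\cW_t$ of $(R,\eps)$-regular paths such that $q_t:=\PP_t(\cW_t\setminus K_t)=o(t)$ as $t\to0$.
\end{hyp}

Identity \eqref{J2} reflects the fact that the noise is additive. Nothing is assumed about the derivative of the flow far from $K_t$. Our main results are the following.

\begin{thm}\label{general}
Assume Hypotheses \ref{H1}, \ref{H2} and \ref{H3}, and let $\cE$ be the Dirichlet form of $P_t$ in $L^2(X,\mu)$. Then $\nabla_H:\FC\to L^2(X,\mu;H)$ is closable in $L^2(X,\mu)$, and the domain $W^{1,2}(X,\mu)$ of its closure satisfies
\begin{equation}\label{mainid}
D(\cE)=W^{1,2}(X,\mu),\qquad\cE(u,u)=\frac12\int_X|\nabla_Hu|_H^2\,d\mu.
\end{equation}
Moreover, every bounded Borel function $u$ which is $H$-Lipschitz with constant $\ell$ belongs to $W^{1,2}(X,\mu)$, and $\int_X|\nabla_Hu|_H^2\,d\mu\le\ell^2$.
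\end{thm}

\begin{thm}\label{main}
Let $\lambda>0$ and $m\in\R$. Let $P_t$ be the semigroup of \eqref{sqe} and let $\mu$ be its reversible probability measure. Then Hypotheses \ref{H1}, \ref{H2} and \ref{H3} hold. In particular \eqref{mainid} holds, so that $\FC$ is dense in $D(\cE)$.
\end{thm}

\begin{cor}\label{consequences}
In the setting of Theorem \ref{main}, let $\diver_\mu:=-\nabla_H^*$.
\begin{enumerate}
\item $D(L)=\{u\in W^{1,2}(X,\mu)\,|\,\nabla_Hu\in D(\diver_\mu)\}$ and $L=\frac12\diver_\mu\nabla_H$.
\item For $\mu$-a.e.\ starting point, the diffusion associated with the closure of \eqref{form} has the same law as the solution of \eqref{sqe}.
\item If a Borel set $B\subseteq X$ is invariant under translations by $H\cap X$, then $\mu(B)\in\{0,1\}$.
\end{enumerate}
\end{cor}

We take the distance used in our penalization from the work of Addona, Cappa and Ferrari \cite{ACF17} on elliptic operators in convex subsets of Wiener spaces. They penalize the Gaussian measure with the distance from the set along the Cameron--Martin space, and they obtain uniform bounds by differentiating the equation. An $L^2$ estimate for the weighted divergence and a finite dimensional approximation then identify the domain. Here the state space carries no Gaussian reference measure, and the infinite counterterm destroys convexity. We therefore move the penalization to the Wiener space of the \emph{noise}, and we penalize the distance from $K_t$.

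The outcome is an asymptotic form, as $t\to0$, of the inequalities
\[t\,|\nabla P_tu|^2\le P_t(u^2)-(P_tu)^2\le t\,P_t|\nabla u|^2,\]
which are classical for convex potentials \cite[Section 4.7]{BGL14}. Gradient bounds of this type were used in \cite{AGS15} to identify Dirichlet forms under a curvature condition. We also borrow the choice of direction in the Bismut--Elworthy--Li formula \cite{EL94}, the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ88}, and the transformation of \eqref{sqe} found by Jagannath and Perkowski \cite{JP23}. The linearization of \eqref{sqe} has been studied for other purposes in \cite{HMt18}, where a localized Bismut-type argument gives the strong Feller property, and in \cite{DHYZ25}.

Section \ref{prelim} collects notation and standard facts. In Section \ref{penal} we introduce the penalization and bound the variance from above. In Section \ref{divsec} we prove the reverse bound by estimating a weighted divergence. Theorem \ref{general} is proved in Section \ref{proofgeneral}. Section \ref{example} deals with the $\Phi^4_3$ model and contains the proofs of Theorem \ref{main} and Corollary \ref{consequences}.

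\section{Notation and preliminaries}\label{prelim}

\subsection{Special classes of functions}
$\FC$ is the space of the functions
\[F(x)=f(\gen{x,l_1},\dots,\gen{x,l_n}),\qquad f\in C_b^\infty(\R^n),\quad l_1,\dots,l_n\in\cT,\]
and $\nabla_HF(x):=\sum_i\partial_if(\gen{x,l_1},\dots,\gen{x,l_n})\,l_i\in\cT$. This class is contained in the one used in \cite{ZZ18}, so our density result applies to that class as well. A function $u:X\to\R$ is \emph{$H$-Lipschitz with constant $\ell$} if $|u(y)-u(z)|\le\ell|y-z|_H$ whenever $y,z\in X$ and $y-z\in H$.

The operators $\Pi_N$ are averages of translations. Hence they are contractions of $H$, of $X$ and of every $\cC^\sigma$, and $\Pi_Nx\to x$ for every $x\in X$.

\subsection{The Dirichlet form}
Under Hypothesis \ref{H1}, $P_t$ is a strongly continuous semigroup of symmetric contractions of $L^2(X,\mu)$, whose norm we denote by $\|\cdot\|_2$. We set
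\[\cE(u)=\cE(u,u):=\sup_{t>0}\frac1t\int_Xu\,(u-P_tu)\,d\mu,\qquad D(\cE):=\{u\,|\,\cE(u)<+\infty\}.\]
$D(\cE)$ is a Hilbert space with the norm $(\|u\|_2^2+\cE(u))^{1/2}$. By the spectral theorem $P_t$ is bounded from $L^2(X,\mu)$ to $D(\cE)$, and $P_tu\to u$ in $D(\cE)$ for $u\in D(\cE)$. Since $P_t$ preserves $C_b(X)$, the space $C_b(X)\cap D(\cE)$ is dense in $D(\cE)$.

For bounded Borel $u$ we denote the variance of $u(\Phi_t(x,\cdot))$ by
\[V_tu(x):=P_t(u^2)(x)-(P_tu(x))^2.\]
If $u\in C_b(X)$, then $V_tu\in C_b(X)$. The spectral theorem also gives
\begin{equation}\label{intvar}
\int_XV_tu\,d\mu=\|u\|_2^2-\|P_tu\|_2^2\le2t\,\cE(u).
\end{equation}

\subsection{Differentiability along $\cH_t$}\label{malliavin}
We write $\EE$ for the expectation on $(\cW_t,\PP_t)$ and $D$ for the Malliavin gradient. Let $f$ be a bounded Borel function on $\cW_t$ with $|f(\omega+g)-f(\omega)|\le C\|g\|$ for all $\omega$ and $g$. Then $f$ belongs to $W^{1,2}(\cW_t,\PP_t)$, it is a.e.\ G\^ateaux differentiable along $\cH_t$ with derivative $Df$, and $\|Df\|\le C$ (see \cite[Section 5.11]{Bog98}). It satisfies the Gaussian Poincar\'e inequality \cite[Section 5.5]{Bog98}
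\begin{equation}\label{poincare}
\EE(f-\EE f)^2\le\EE\|Df\|^2.
\end{equation}
If $\gamma$ is a bounded progressively measurable $H$-valued process, then \cite[Section 1.3]{Nua06}
\begin{equation}\label{duality}
\EE\gen{Df,\gamma}_{\cH_t}=\EE\Big[f\int_0^t\gen{\gamma_s,d\omega_s}\Big],\qquad
\EE\Big(\int_0^t\gen{\gamma_s,d\omega_s}\Big)^2=\EE\|\gamma\|^2.
\end{equation}

\subsection{Besov spaces}
This subsection is needed only in Section \ref{example}. We refer to \cite[Chapter 2]{BCD11} and \cite[Appendix A]{MW17}. We write $B^\sigma_p=B^\sigma_{p,\infty}(\TT^3)$, $\cC^\sigma=B^\sigma_\infty$ and $H^\sigma=B^\sigma_{2,2}$. For $p\le p'$ we have
\[B^\sigma_{p'}\subseteq B^\sigma_p\subseteq B_{p'}^{\sigma-3(1/p-1/p')},\qquad B^0_{p,1}\subseteq L^p\subseteq B^0_p.\]
We use the estimates
\begin{align}
\|Zf\|_{B_p^{-\beta}}&\lesssim\|Z\|_{\cC^{-\beta}}\|f\|_{B_p^\alpha},&&0<\beta<\alpha,\label{prod}\\
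\|fg\|_{B_p^\alpha}&\lesssim\|f\|_{L^\infty}\|g\|_{B^\alpha_p}+\|f\|_{B^\alpha_{p_1}}\|g\|_{L^{p_2}},&&0<\alpha<1,\ \tfrac1p=\tfrac1{p_1}+\tfrac1{p_2},\label{leib}\\
\|e^{sA}f\|_{B^{\sigma'}_{p,1}}&\lesssim s^{-(\sigma'-\sigma)/2}\|f\|_{B^\sigma_p},&&\sigma<\sigma',\ 0<s\le1.\label{heat}
\end{align}
Note that $H^1\subseteq\cC^{-1/2}\subseteq X$. By \eqref{prod}, multiplication by an element of $\cC^{0.99}$ is a bounded operator on $X$.

For $t\le1$, $c\in[0,1]$ and a Banach space $E$ we put
\[L^{[c]}E:=L^{1/c}(0,t;E).\]
These spaces increase with $c$, and the indices $c$ add up in H\"older's inequality. Let
\[If(s):=\int_0^se^{(s-r)A}f_r\,dr.\]
Suppose that $\|e^{sA}\|_{E\to E'}\lesssim s^{-k}$ with $k\ge0$, that $0\le c\le b\le1$, and that $1+c-b-k>0$. Then Young's inequality gives
\begin{equation}\label{young}
\|If\|_{L^{[c]}E'}\lesssim t^{1+c-b-k}\|f\|_{L^{[b]}E}.
\end{equation}
In the cases with $c=0$ used below, $If$ is continuous with values in $E'$. Finally, the energy estimate gives
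\begin{equation}\label{energy}
\|If\|_{C([0,t];H^1)}+\|If\|_{L^2(0,t;H^2)}\lesssim\|f\|_{\cH_t}.
\end{equation}
The implicit constants do not depend on $t\le1$.

\section{Penalization along the Cameron--Martin space}\label{penal}

In this section and in the next one we assume Hypotheses \ref{H1} and \ref{H3}, and we fix $R,\eps>0$ and $t\in(0,1]$. Let
\[d(\omega):=\inf\{\|g\|\,|\,\omega-g\in K_t\}\in[0,+\infty],\qquad\chi:=\max\{1-2d,0\}.\]
Thus $d$ is the distance from $K_t$ along $\cH_t$, as in \cite[Section 5.2]{ACF17} and \cite[Example 5.4.10]{Bog98}. Its sublevel sets are compact, so $\chi$ is Borel. Moreover $\chi$ is Lipschitz along $\cH_t$ with constant $2$. It attains its maximum on $K_t$ and its minimum on $\{\chi=0\}$, so $D\chi=0$ a.e.\ on both sets. In particular
\begin{equation}\label{chi}
0\le1-\chi\le\mathbf 1_{\cW_t\setminus K_t},\qquad\EE\|D\chi\|^2\le4q_t.
\end{equation}
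At every point of $\{d<1\}$ the derivatives $J$ of Definition \ref{regular} exist and satisfy \eqref{J1} and \eqref{J2}.

\begin{lemma}\label{chain}
Let $x\in B_R$, let $u$ be bounded, Borel and $H$-Lipschitz with constant $\ell$, and put $\varphi(\omega):=u(\Phi_t(x,\omega))$. Then $\chi\varphi$ is Lipschitz along $\cH_t$, and a.e.
\begin{equation}\label{chain1}
\|D(\chi\varphi)\|\le(1+\eps)\sqrt t\,\ell+\|u\|_\infty\|D\chi\|.
\end{equation}
If $u\in\FC$, then a.e.
\begin{equation}\label{chain2}
\gen{D(\chi\varphi),g}_{\cH_t}=\chi\gen{\nabla_Hu(\Phi_t),J_t(0,g)}+\varphi\gen{D\chi,g}_{\cH_t}\qquad\text{for all }g\in\cH_t,
\end{equation}
where the first term on the right is $0$ on $\{\chi=0\}$.
\end{lemma}

\begin{proof}
Fix $\omega$ and $g$, and write $\omega^r=\omega+rg$. The set $O$ of those $r$ with $d(\omega^r)<1$ is open. For $l\in\cT$, the function $r\mapsto\gen{\Phi_t(x,\omega^r),l}$ is differentiable on $O$, and by \eqref{J1} its derivative is bounded by $(1+\eps)\sqrt t\,\|g\|\,|l|_H$. So on every interval contained in $O$ the increments of $\Phi_t(x,\omega^r)$ belong to $H$, and $r\mapsto\varphi(\omega^r)$ is Lipschitz with constant $(1+\eps)\sqrt t\,\ell\|g\|$. Near a point outside $O$ the function $r\mapsto\chi(\omega^r)$ vanishes. Hence $\chi\varphi$ is Lipschitz along $\cH_t$, with constant $(1+\eps)\sqrt t\,\ell+2\|u\|_\infty$.

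At a point $\omega$ where $\chi$ and $\chi\varphi$ are both differentiable, divide the identity
\[(\chi\varphi)(\omega^r)-(\chi\varphi)(\omega)=\chi(\omega)\big(\varphi(\omega^r)-\varphi(\omega)\big)+\varphi(\omega^r)\big(\chi(\omega^r)-\chi(\omega)\big)\]
by $r$ and let $r\to0$. If $\chi(\omega)>0$, then $0\in O$, and we get \eqref{chain1} and \eqref{chain2}. If $\chi(\omega)=0$, then $D\chi(\omega)=0$, so $D(\chi\varphi)(\omega)=0$ too.
\end{proof}

\begin{pro}\label{varupper}
Let $x$ and $u$ be as in Lemma \ref{chain}. Then
\[V_tu(x)^{1/2}\le(1+\eps)\sqrt t\,\ell+3\|u\|_\infty\sqrt{q_t}.\]
If $u\in\FC$, then $\ell$ can be replaced by $\big(P_t|\nabla_Hu|_H^2(x)\big)^{1/2}$.
\end{pro}

\begin{proof}
Write $\varphi=\chi\varphi+(1-\chi)\varphi$. By \eqref{poincare} and \eqref{chi},
\[V_tu(x)^{1/2}\le\big(\EE\|D(\chi\varphi)\|^2\big)^{1/2}+\|u\|_\infty\sqrt{q_t}.\]
The first claim now follows from \eqref{chain1} and \eqref{chi}. If $u\in\FC$, then \eqref{chain2} and \eqref{J1} give \eqref{chain1} with $|\nabla_Hu(\Phi_t)|_H$ in place of $\ell$.
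\end{proof}

\section{The divergence operator and a gradient estimate}\label{divsec}

We replace $\PP_t$ by the penalized measure $\chi\,\PP_t$ and define
\[Q_tu(x):=\EE\big[\chi\,u(\Phi_t(x,\cdot))\big],\qquad c_t:=\frac{(1+\eps)(1+2\sqrt{q_t})}{\sqrt t}.\]
By \eqref{chi} we have $|Q_tu-P_tu|\le q_t\|u\|_\infty$. The weight $\chi$ does not depend on $x$. For this reason the gradient of $Q_tu$ is controlled by the variance of $u$, with no error term involving $\|u\|_\infty$.

\begin{lemma}\label{bismut}
Let $F\in\FC$, $x\in B_R$ and $h\in\cT$. Then
\begin{equation}\label{derQ}
\partial_hQ_tF(x)=\EE\big[\chi\gen{\nabla_HF(\Phi_t),J_t(h,0)}\big],
\end{equation}
and
\begin{equation}\label{reverse}
|\partial_hQ_tF(x)|\le c_t\,|h|_H\,V_tF(x)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{J1} we have $|J_s(h,0)|_H\le(1+\eps)|h|_H$ on $\{d<1\}$, for all starting points in $B_R$. So \eqref{derQ} follows from the mean value theorem and dominated convergence.

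For all $(s,\omega)\in[0,t]\times\cW_t$ consider the limit
\[\lim_{k\to\infty}k\big(\Phi_s(x+h/k,\omega)-\Phi_s(x,\omega)\big).\]
If it exists in $X$ and is an element of $H$ of norm at most $(1+\eps)|h|_H$, let $\gamma_s(\omega)$ be $t^{-1}$ times this limit. Otherwise let $\gamma_s(\omega)=0$. The map $\gamma$ is Borel and $\gamma_s$ depends only on $\omega|_{[0,s]}$, so $\gamma$ is progressively measurable. Moreover
\[\|\gamma\|\le(1+\eps)|h|_H/\sqrt t\quad\text{everywhere},\qquad\gamma=t^{-1}J(h,0)\quad\text{on }\{d<1\}.\]

Apply Lemma \ref{chain} to $u=F-P_tF(x)$, so that $\EE\varphi^2=V_tF(x)$. By \eqref{derQ}, \eqref{J2}, \eqref{chain2} and \eqref{duality},
\begin{align*}
\partial_hQ_tF(x)&=\EE\big[\chi\gen{\nabla_HF(\Phi_t),J_t(0,\gamma)}\big]
=\EE\big[\gen{D(\chi\varphi),\gamma}_{\cH_t}-\varphi\gen{D\chi,\gamma}_{\cH_t}\big]\\
&=\EE\Big[\varphi\Big(\chi\int_0^t\gen{\gamma_s,d\omega_s}-\gen{D\chi,\gamma}_{\cH_t}\Big)\Big].
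\end{align*}
The factor multiplying $\varphi$ is minus the Gaussian divergence of $\chi\gamma$. By \eqref{duality} and \eqref{chi} its norm in $L^2(\PP_t)$ is at most $c_t|h|_H$. The Cauchy--Schwarz inequality gives \eqref{reverse}.
\end{proof}

\begin{pro}\label{lipQ}
For $u\in C_b(X)$ and $y,z\in B_R\cap\cT$ we have
\[|Q_tu(y)-Q_tu(z)|\le c_t\,|y-z|_H\int_0^1V_tu\big(z+r(y-z)\big)^{1/2}\,dr.\]
\end{pro}

\begin{proof}
For $u\in\FC$ we integrate \eqref{reverse} along the segment. The inequality is preserved under pointwise limits of uniformly bounded sequences of functions $u$. If $u\in C_b(X)$, then $u$ is such a limit of the functions $u\circ\Pi_N$. By mollification in $\cT_N$, each $u\circ\Pi_N$ is such a limit of elements of $\FC$.
\end{proof}

\section{Proof of the general result}\label{proofgeneral}

Proposition \ref{varupper} holds only on bounded sets. The next lemma shows that this is enough. Its proof is a discrete version of the decomposition in \cite{LZ88}.

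\begin{lemma}\label{LZ}
Assume Hypothesis \ref{H1}. Let $u$ be bounded and Borel, and suppose that
\[\limsup_{\tau\to0}\frac1\tau\int_{B_R}V_\tau u\,d\mu\le a\qquad\text{for every }R>0.\]
Then $u\in D(\cE)$ and $2\cE(u)\le a$.
\end{lemma}

\begin{proof}
Let $(\phi_s)$ be the Markov process with initial law $\mu$. Fix $t>0$ and $n\ge1$. Put $\tau=t/n$, $x_k=\phi_{k\tau}$ and, for $0\le k<n$,
\[\xi_k=\mathbf 1_{B_R}(x_k)\big(u(x_{k+1})-P_\tau u(x_k)\big),\qquad
\xi_k^*=\mathbf 1_{B_R}(x_{k+1})\big(u(x_k)-P_\tau u(x_{k+1})\big).\]
The $\xi_k$ are martingale differences, so $\sum_k\xi_k$ has second moment $n\int_{B_R}V_\tau u\,d\mu$. By symmetry $(x_n,\dots,x_0)$ has the same law as $(x_0,\dots,x_n)$, so $\sum_k\xi_k^*$ has the same second moment.

On the event $\Omega_R=\{\sup_{s\le t}\|\phi_s\|_X<R\}$ the difference of the two sums telescopes:
\[\sum_k\xi_k-\sum_k\xi_k^*=(u+P_\tau u)(\phi_t)-(u+P_\tau u)(\phi_0).\]
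Let $n\to\infty$. Since $P_\tau u\to u$ in $L^2(X,\mu)$, we obtain
\[\EE\big[\mathbf 1_{\Omega_R}(u(\phi_t)-u(\phi_0))^2\big]\le ta.\]
The paths are continuous, so $\Omega_R$ increases to an event of probability one. Therefore $2\int_Xu\,(u-P_tu)\,d\mu=\EE(u(\phi_t)-u(\phi_0))^2\le ta$ for every $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We split the proof into three steps.

\smallskip\noindent\textbf{Step 1: upper bounds for the energy.}
Let $F\in\FC$. By Proposition \ref{varupper}, the invariance of $\mu$ and the condition $q_t=o(t)$,
\[\limsup_{t\to0}\frac1t\int_{B_R}V_tF\,d\mu\le(1+\eps)^2\int_X|\nabla_HF|_H^2\,d\mu\]
for all $R,\eps>0$. Lemma \ref{LZ} yields $F\in D(\cE)$ and $2\cE(F)\le\int_X|\nabla_HF|_H^2\,d\mu$. In the same way, a bounded Borel function $u$ which is $H$-Lipschitz with constant $\ell$ belongs to $D(\cE)$, and $2\cE(u)\le\ell^2$.

\smallskip\noindent\textbf{Step 2: the energy of cylindrical functions.}
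Let $F\in\FC$ and $x\in X$. Put $h=\nabla_HF(x)\in\cT$ and $\ell=\sup|\nabla_HF|_H$, and fix $R>\|x\|_X$ and $\eps>0$. By \eqref{derQ}, \eqref{J1} and \eqref{chi},
\[\partial_hQ_tF(x)\ge\EE\gen{\nabla_HF(\Phi_t),e^{tA}h}-(\eps+q_t)\ell|h|_H.\]
As $t\to0$ the right-hand side tends to $|h|_H^2-\eps\ell|h|_H$. We use \eqref{reverse} and then let $\eps\to0$, to find
\[\liminf_{t\to0}t^{-1}V_tF(x)\ge|\nabla_HF(x)|_H^2.\]
Fatou's lemma, \eqref{intvar} and Step 1 now give
\begin{equation}\label{oncyl}
2\cE(F)=\int_X|\nabla_HF|_H^2\,d\mu,\qquad F\in\FC.
\end{equation}
Since $\cE$ is closed, \eqref{oncyl} shows that $\nabla_H$ is well defined on $\mu$-classes and closable. It also shows that $W^{1,2}(X,\mu)$ is the closure of $\FC$ in $D(\cE)$, and that \eqref{oncyl} extends to this space.

\smallskip\noindent\textbf{Step 3: density.}
It remains to approximate a function $u\in C_b(X)\cap D(\cE)$, and we may assume $\|u\|_\infty\le1$. Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta=1$ on $(-\infty,1]$, $\vartheta=0$ on $[2,+\infty)$ and $|\vartheta'|\le2$. Given $b,\eps>0$, choose $R$ so that $\{G\le2b\}\subseteq B_R$. For $t\in(0,1]$ and $N\ge1$ define
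\[w_N(y):=\vartheta(G(y)/b)\,Q_tu(y),\qquad y\in\cT_N.\]
This function has compact support in $B_R\cap\cT_N$. By Proposition \ref{lipQ} and the continuity of $V_tu$, it is Lipschitz, and Lebesgue-a.e.
\[|\nabla_Nw_N|_H\le\Gamma_N:=c_t(V_tu)^{1/2}+\frac2b|\nabla_NG|_H.\]

Let $w_{N,k}$ be standard mollifications of $w_N$ in $\cT_N$. They converge uniformly to $w_N$, and their gradients are bounded uniformly in $k$. Since $\Gamma_N$ is continuous, $\limsup_k|\nabla_Nw_{N,k}|_H\le\Gamma_N$ at \emph{every} point of $\cT_N$. The functions $F_{N,k}:=w_{N,k}\circ\Pi_N$ belong to $\FC$, and $|\nabla_HF_{N,k}|_H\le|\nabla_Nw_{N,k}|_H\circ\Pi_N$ because $\Pi_N$ is a contraction of $H$.

Now $(V_tu)\circ\Pi_N\to V_tu$ pointwise and boundedly. So Hypothesis \ref{H2} and \eqref{intvar} give
\[\limsup_{N}\,\limsup_{k}\|\nabla_HF_{N,k}\|_{L^2(X,\mu;H)}\le(1+\eps)(1+2\sqrt{q_t})\sqrt{2\cE(u)}+\frac{2\sqrt{M_G}}b.\]
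Similarly $(P_tu)\circ\Pi_N\to P_tu$ pointwise and boundedly, and $\mu(G\circ\Pi_N>b)\le M_G/b$. Hence
\[\limsup_{N}\,\limsup_{k}\|F_{N,k}-u\|_2\le\sqrt{M_G/b}+q_t+\|P_tu-u\|_2.\]
We choose first $b$ large and $\eps$ small, then $t$ small, then $N$ and $k$ large. In view of \eqref{oncyl}, this produces a sequence $F_j\in\FC$ with
\[F_j\to u\ \text{ in }L^2(X,\mu),\qquad\limsup_j\cE(F_j)\le\cE(u).\]
The sequence is bounded in the Hilbert space $D(\cE)$, so it converges weakly to $u$ there. The bound on the norms makes the convergence strong. Thus $D(\cE)=W^{1,2}(X,\mu)$, and the last assertion of the theorem follows from Step 1.
\end{proof}

\section{The $\Phi^4_3$ model}\label{example}

\subsection{Known results}\label{known}
Let $\rho_\delta*$ be the Fourier multiplier on $\TT^3$ with symbol $\varrho(\delta k)$, where $\varrho$ is smooth, radial and compactly supported, and $\varrho(0)=1$. For every $x\in X$ and every continuous path $\omega$, the problem
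\begin{equation}\label{moll}
\partial_t\Phi^\delta=A\Phi^\delta-\lambda(\Phi^\delta)^3+(m+3\lambda a_\delta-3\lambda^2b_\delta)\Phi^\delta+\rho_\delta*\partial_t\omega,\qquad\Phi^\delta_0=\rho_\delta*x,
\end{equation}
has a unique global solution $\Phi^\delta(x,\omega)$. It is smooth in space and continuous in $(x,\omega)$. To see this, subtract the solution of the linear equation and use the maximum principle. Here $a_\delta$ and $b_\delta$ are the usual renormalization constants, normalized as in \cite{JP23}.

\begin{thm}\label{black}
Let $\lambda>0$ and $m\in\R$.
\begin{enumerate}
\item For $x\in X$ and $T>0$, $\Phi^\delta(x,\cdot)$ converges in probability in $C([0,T];X)$ as $\delta\to0$. The limit is a Markov process, and its semigroup $P_t$ preserves $C_b(X)$.
\item $P_t$ has exactly one invariant probability measure $\mu$.
\item $\int_X\|x\|_{\cC^{-\sigma}}^p\,d\mu<+\infty$ for all $\sigma>1/2$ and $1\le p<+\infty$.
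\end{enumerate}
\end{thm}

The convergence is proved in \cite{Hai14,CC18}, and the absence of explosion in \cite{MW17}. For the Markov and Feller properties see \cite{HMk18,HMt18} and \cite[Lemma 4.1]{ZZ18}. The existence of $\mu$ and its moments follow from the main estimate of \cite{MW17}, which is uniform in the initial datum. Uniqueness is due to \cite{HMt18,HS22}, and we need it only for Corollary \ref{consequences}(3).

The symmetry of $P_t$ with respect to $\mu$ is what makes $\cE$ meaningful, and it is part of the setting of Theorem \ref{main}. It is inherited from the lattice approximations, see \cite{HMk18} and \cite[Lemma 4.2]{ZZ18}. These papers take $\lambda$ small in order to have tightness of the lattice measures, which is now known for every $\lambda$ \cite{GH21}.

We also need the transformation of \cite[Section 2 and Appendix]{JP23}. Let $\widehat\cW$ be the Polish space of two-sided continuous paths in $H^{-2}$ vanishing at time $0$, endowed with the Wiener measure.

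\begin{pro}[Jagannath--Perkowski]\label{JP}
There are a sequence $\delta_n\to0$ and random functions $\Xi^n=(Y^n,\Psi^n,Z_0^n,Z_1^n,Z_2^n)$ on $[1,2]\times\TT^3$, smooth in space, with the following properties for a.e.\ $\omega\in\widehat\cW$.
\begin{enumerate}
\item $\Xi^n$ converges to a limit $\Xi$ in $C([1,2];\cC^{0.99}\times X^4)$.
\item Let $\phi$ be smooth in space and solve the equation in \eqref{moll} on a subinterval of $[1,2]$, with $\delta=\delta_n$ and with an additional forcing term $f$. Then $v=e^{Y^n}(\phi-\Psi^n)$ solves
\[\partial_tv=Av-2\nabla Y^n\cdot\nabla v-\lambda e^{-2Y^n}v^3+Z^n_2v^2+Z^n_1v+Z^n_0+e^{Y^n}f.\]
\end{enumerate}
\end{pro}

In \cite{JP23} this is written for $\lambda=1$, $m=0$ and $f=0$, and our $v$ is called $u$. Our $Y$ is three times the solution of the linear equation driven by the Wick square of the free solution. We have passed to an almost surely convergent subsequence, and we work away from the time $0$ at which the auxiliary objects are started.

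Part (2) is a pointwise computation, so it does not depend on the initial condition, and a forcing $f$ just adds $e^{Y^n}f$. Taking $f=m\phi$ shows that the mass term adds $m$ to $Z_1^n$ and $me^{Y^n}\Psi^n$ to $Z_0^n$. Finally, the substitution $\phi\mapsto\sqrt\lambda\,\phi$ reduces a general $\lambda$ to $\lambda=1$ with noise $\sqrt\lambda\,\omega$. This only multiplies by constants the stochastic terms of which $\Xi^n$ is a continuous function.

We now fix a version of the flow. For $x\in X$ put $n_0(x)=0$, and let $n_k(x)$ be the least $n>n_{k-1}(x)$ such that
\[\PP_1\Big(\sup_{s\le1}\|\Phi_s^{\delta_i}(x,\cdot)-\Phi_s^{\delta_j}(x,\cdot)\|_X>2^{-k}\Big)\le2^{-k}\qquad\text{for all }i,j\ge n.\]
These are Borel functions of $x$. Let $\Phi_s(x,\omega)$ be the limit in $X$ of $\Phi_s^{\delta_n}(x,\omega)$ along $n=n_k(x)$ if it exists, and $0$ otherwise. By Theorem \ref{black}(1) and the Borel--Cantelli lemma, Hypothesis \ref{H1} holds. Moreover
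\begin{equation}\label{version}
\Phi_s(x,\omega)=\lim_{n\to\infty}\Phi_s^{\delta_n}(x,\omega)\quad\text{at every }(s,x,\omega)\text{ where this limit exists}.
\end{equation}

\subsection{The transformed equation}
This subsection and the next one are deterministic. Let $t\le1$, and let $\Xi=(Y,\Psi,Z_0,Z_1,Z_2)$ belong to $C([0,t];\cC^{0.99}\times X^4)$, with norm $\|\Xi\|$. Put
\[\cN(v):=-2\nabla Y\cdot\nabla v-\lambda e^{-2Y}v^3+Z_2v^2+Z_1v+Z_0.\]
For $x\in X$ and $g_0\in\cH_t$ we consider the equation
\begin{equation}\label{mild}
v_s=e^{sA}\big(e^{Y(0)}(x-\Psi(0))\big)+I(e^Yg_0)(s)+I\cN(v)(s).
\end{equation}
The forcing $g_0$ is only square integrable, so we use norms which are integrated in time:
\[\cV_t:=L^{[0.26]}L^\infty\cap L^{[0.52]}B^{0.52}_{30}\cap L^{[0.78]}B^{1.02}_5,\qquad\cS_t:=L^{[0.78]}B^{-0.51}_{30}.\]

\begin{lemma}\label{fixed}
For every $M,R>0$ there are $t_0\in(0,1]$ and $C_0>0$ with the following properties. If $t\le t_0$, $\|\Xi\|<M$, $x\in B_R$ and $\|g_0\|<1$, then \eqref{mild} has exactly one solution $v\in\cV_t$, and
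\[\|v\|_{\cV_t}\le C_0+1,\qquad\|I\cN'(v)\|_{\cV_t\to\cV_t}\le1/2.\]
The function $\Theta(\Xi,x,g_0):=\Psi+e^{-Y}v$ belongs to $C([0,t];X)$. As an element of this space it is continuous in $(\Xi,x,g_0)$ and continuously differentiable in $(x,g_0)$.
\end{lemma}

\begin{proof}
\emph{The free terms.} Let $v_0\in X$. By \eqref{heat} the norms of $e^{sA}v_0$ in $L^\infty$, $\cC^{0.52}$ and $\cC^{1.02}$ are at most $C\|v_0\|_X$ times $s^{-0.255}$, $s^{-0.515}$ and $s^{-0.765}$, respectively. So $e^{\cdot A}$ is bounded from $X$ to $\cV_t\cap C([0,t];X)$.

Let $f\in\cH_t$. By \eqref{energy} and interpolation, $If$ belongs to $L^{[0.26]}H^{1.52}\cap L^{[0.5]}H^2$. Moreover $H^{1.52}\subseteq L^\infty$ and $H^2\subseteq B_5^{1.1}\subseteq B_{30}^{0.6}$. So $I$ is bounded from $\cH_t$ to $\cV_t\cap C([0,t];X)$. Hence the sum of the first two terms in \eqref{mild} has norm at most $C_0=C_0(M,R)$ in $\cV_t$.

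\emph{The nonlinearity.} By \eqref{prod}, \eqref{leib} and the embedding $B_5^{-0.01}\subseteq B_{30}^{-0.51}$,
\begin{align*}
\|\nabla Y\cdot\nabla v\|_{B_{30}^{-0.51}}+\|Z_1v\|_{B_{30}^{-0.51}}&\lesssim\|v\|_{B_5^{1.02}}+\|v\|_{B_{30}^{0.52}},\\
\|Z_2v_1v_2\|_{B_{30}^{-0.51}}&\lesssim\|v_1\|_{L^\infty}\|v_2\|_{B_{30}^{0.52}}+\|v_1\|_{B_{30}^{0.52}}\|v_2\|_{L^\infty},\\
\|e^{-2Y}v_1v_2v_3\|_{B_{30}^{-0.51}}&\lesssim\|v_1\|_{L^\infty}\|v_2\|_{L^\infty}\|v_3\|_{L^\infty}.
\end{align*}
Since $0.26+0.52=3\cdot0.26=0.78$, the map $\cN:\cV_t\to\cS_t$ is a cubic polynomial. Its coefficients are multilinear maps which are bounded in terms of $M$ and $\lambda$ and depend continuously on $\Xi$.

\emph{The integral operator.} We have $B_{30}^{-0.51}\subseteq\cC^{-0.61}$ and $B_{30}^{1.02}\subseteq B_5^{1.02}$. So \eqref{heat} and \eqref{young} apply with $E=B_{30}^{-0.51}$, $b=0.78$ and the following values:
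\[\begin{array}{c|cccc}
E'&L^\infty&B_{30}^{0.52}&B_5^{1.02}&\cC^{-1/2}\\ \hline
k&0.305&0.515&0.765&0.055\\
c&0.26&0.52&0.78&0\\
1+c-b-k&0.175&0.225&0.235&0.165
\end{array}\]
Thus $I$ maps $\cS_t$ into $\cV_t\cap C([0,t];X)$, with norm at most $Ct^{1/7}$.

\emph{Conclusion.} Choose $t_0$ so small that, for all $t\le t_0$, the map $I\cN$ and its derivative have norm at most $1/2$ on the ball of radius $C_0+1$ of $\cV_t$. The contraction principle gives a unique solution in this ball. If $v\in\cV_t$ is any solution, then $s\mapsto\|v\|_{\cV_s}$ is continuous and tends to $0$ as $s\to0$. It cannot take the value $C_0+1$, because \eqref{mild} would then bound it by $C_0+1/2$. So $v$ lies in the ball.

The fixed point of a uniform contraction inherits the continuous and the $C^1$ dependence on parameters. Inserting $v$ in the right-hand side of \eqref{mild} gives the same dependence in $C([0,t];X)$.
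\end{proof}

\subsection{Differentiation along $H$}
Put $\osc Y:=\sup_{r,s\le t}\|Y(r)-Y(s)\|_{L^\infty}$.

\begin{lemma}\label{linear}
For every $M,R>0$ there are $t_1\in(0,t_0]$ and $C_1>0$ with the following properties. Let $t\le t_1$, and let $\Xi$, $x$, $g_0$ be as in Lemma \ref{fixed}. Let $J(h,g)$ be the derivative of $\Theta(\Xi,\cdot,\cdot)$ at $(x,g_0)$ in the direction $(h,g)\in\cT\times\cH_t$. Then $J(h,g)\in C([0,t];H)$, identity \eqref{J2} holds, and for $s\le t$
\begin{equation}\label{Jest}
|J_s(h,g)-e^{sA}h-Ig(s)|_H\le C_1\big(t^{1/7}+\osc Y\big)\big(|h|_H+\sqrt t\,\|g\|\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $J(h,g)=e^{-Y}w$, where $w$ is the unique solution in $\cV_t$ of
\begin{equation}\label{lin}
w=w^0+I\cN'(v)w,\qquad w^0_s:=e^{sA}(e^{Y(0)}h)+I(e^Yg)(s).
\end{equation}
Here
\begin{equation}\label{Nprime}
\cN'(v)w=-2\nabla Y\cdot\nabla w-3\lambda e^{-2Y}v^2w+2Z_2vw+Z_1w.
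\end{equation}
In this proof the constants depend only on $M$, $R$ and $\lambda$.

\smallskip\noindent\textbf{Step 1: an estimate in $H$.}
Let $\cU_t:=C([0,t];H)\cap L^{[0.52]}H^{1.02}$. By interpolation
\[\cU_t\subseteq L^{[0.27]}H^{0.52}\cap L^{[0.06]}H^{0.1}.\]
Since $H^{0.1}\subseteq L^{15/7}$ and $\frac1{30}+\frac7{15}=\frac12$, estimate \eqref{leib} gives
\[\|vw\|_{B_2^{0.52}}\lesssim\|v\|_{L^\infty}\|w\|_{H^{0.52}}+\|v\|_{B_{30}^{0.52}}\|w\|_{H^{0.1}}.\]
By \eqref{prod}, the four terms in \eqref{Nprime} are therefore bounded by $C\|w\|_{\cU_t}$ in $L^{[b]}B_2^{-0.51}$, with $b=0.52$, $0.52$, $0.58$ and $0.27$, respectively.

We apply \eqref{young} with $E=B_2^{-0.51}$ and $b=0.58$. For $(E',k,c)=(H,0.255,0)$ we gain $t^{0.165}$, and for $(E',k,c)=(H^{1.02},0.765,0.52)$ we gain $t^{0.175}$. Hence
\[\|I\cN'(v)\|_{\cU_t\to\cU_t}\le Ct^{1/7},\]
and we choose $t_1$ so that this is at most $1/2$.

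Since $\|e^{sA}\|_{H\to H^{1.02}}\lesssim s^{-0.51}$, the map $e^{\cdot A}$ is bounded from $H$ to $\cU_t$. Minkowski's inequality then yields
\[\|w^0\|_{\cU_t}\lesssim|h|_H+\int_0^t|g_s|_H\,ds\le|h|_H+\sqrt t\,\|g\|.\]
The Neumann series for \eqref{lin} converges both in $\cV_t$ and in $\cU_t$. So $w\in\cU_t$, and
\begin{equation}\label{ww0}
\sup_{s\le t}|w_s-w_s^0|_H\lesssim t^{1/7}\big(|h|_H+\sqrt t\,\|g\|\big).
\end{equation}

\smallskip\noindent\textbf{Step 2: removal of the exponentials.}
Let $p_s\ge0$ be the kernel of $e^{sA}$. For $r<s\le t$, the operator $e^{-Y(s)}e^{(s-r)A}e^{Y(r)}-e^{(s-r)A}$ has the kernel
\[p_{s-r}(z-z')\big(e^{Y(r,z')-Y(s,z)}-1\big).\]
Its modulus is at most $Cp_{s-r}(z-z')(|z-z'|^{0.99}+\osc Y)$. By Young's inequality the operator has norm at most $C(t^{0.49}+\osc Y)$ on $H$. Consequently
\[|e^{-Y(s)}w^0_s-e^{sA}h-Ig(s)|_H\lesssim(t^{0.49}+\osc Y)\big(|h|_H+\sqrt t\,\|g\|\big).\]
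Together with \eqref{ww0} this proves \eqref{Jest}.

\smallskip\noindent\textbf{Step 3: proof of \eqref{J2}.}
Let $w$ solve \eqref{lin} with $g=0$, and put $f=\cN'(v)w$. By Fubini's theorem
\[Iw(s)=se^{sA}(e^{Y(0)}h)+\int_0^s(s-r)e^{(s-r)A}f_r\,dr=sw_s-\int_0^se^{(s-r)A}rf_r\,dr.\]
Hence $\tilde w_s:=(s/t)w_s$ satisfies $\tilde w=I(t^{-1}w)+I\cN'(v)\tilde w$. This is \eqref{lin} for the direction $(0,t^{-1}J(h,0))$. Since $\tilde w\in\cV_t$ and $\tilde w_t=w_t$, uniqueness gives \eqref{J2}.
\end{proof}

\subsection{Proof of the main result and of its corollary}

\begin{proof}[Proof of Theorem \ref{main}]
Hypothesis \ref{H1} was checked in Section \ref{known}.

\smallskip\noindent\textbf{Step 1: Hypothesis \ref{H2}.}
Let $\Lambda:=(1-\Delta)^{-0.505/2}$ and $p:=1000$, and put
\[G(x):=\int_{\TT^3}(\Lambda x)^p\,dz,\qquad x\in\cT.\]
Since $0.505+3/p<0.51$, we have $\|x\|_X\lesssim\|x\|_{B_p^{-0.505}}\lesssim G(x)^{1/p}$. So the sublevel sets of $G$ are bounded in $X$. Since $\Lambda$ is a contraction of $H$,
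\[G(x)\le\|\Lambda x\|_{L^\infty}^p,\qquad|\nabla_NG(x)|_H\le p\|\Lambda x\|_{L^\infty}^{p-1}.\]
Finally $\|\Lambda\Pi_Nx\|_{L^\infty}\lesssim\|x\|_{\cC^{-0.502}}$ uniformly in $N$. So $M_G<+\infty$ by Theorem \ref{black}(3).

\smallskip\noindent\textbf{Step 2: short pieces of a typical path are regular.}
Fix $R,\eps>0$ and $\zeta\in(0,1/2)$. The random variable $\Xi$ of Proposition \ref{JP} is a limit of functions which are smooth in space, so it takes values in a separable space. By Lusin's theorem there is a compact set $\cK\subseteq\widehat\cW$, of probability at least $1-\zeta$, on which the conclusions of Proposition \ref{JP} hold and $\omega\mapsto\Xi$ is continuous. Then $\Xi(\cK)$ is compact. So $\|\Xi\|<M$ on $\cK$ for some $M$, and the corresponding functions $Y$ are equicontinuous in time.

Let $t\le t_1(M,R)$ be so small that $C_1(t^{1/7}+\osc Y)\le\eps$ on every subinterval of $[1,2]$ of length $t$, for all $\omega\in\cK$. For $r\in[1,2-t]$ define the continuous map
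\[S_r:\widehat\cW\to\cW_t,\qquad S_r\omega:=\big(\omega(r+s)-\omega(r)\big)_{s\in[0,t]}.\]
We claim that $S_r\omega$ is $(R,\eps)$-regular for every $\omega\in\cK$.

Let $x\in B_R$ and $\|g_0\|<1$. After a time shift by $r$, the function $\Phi^{\delta_n}(x,S_r\omega+g_0)$ solves the equation in \eqref{moll} on $[r,r+t]$, with noise $\omega$ and additional forcing $\rho_{\delta_n}*g_0$. Its transform in Proposition \ref{JP}(2) is continuous in time with values in smooth functions, so it belongs to $\cV_t$. We have $\rho_{\delta_n}*x\to x$ in $X$, $\rho_{\delta_n}*g_0\to g_0$ in $\cH_t$ and $\Xi^n\to\Xi$. So for large $n$ the uniqueness in Lemma \ref{fixed} gives
\[\Phi^{\delta_n}(x,S_r\omega+g_0)=\Theta\big(\Xi^n(r+\cdot),\rho_{\delta_n}*x,\rho_{\delta_n}*g_0\big)\qquad\text{on }[0,t].\]
By the continuity of $\Theta$ and by \eqref{version},
\[\Phi(x,S_r\omega+g_0)=\Theta\big(\Xi(r+\cdot),x,g_0\big)\qquad\text{on }[0,t].\]
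This holds for all $x\in B_R$ and all $g_0$ with $\|g_0\|<1$, with no exceptional set. Since $|Ig(s)|_H\le\sqrt t\,\|g\|$, the claim follows from Lemma \ref{linear}.

\smallskip\noindent\textbf{Step 3: Hypothesis \ref{H3}.}
We have no moment bounds for $\Xi$, which involves exponentials of $Y$. The rate $o(t)$ comes from independence instead. Let $n=\lfloor1/t\rfloor$ and $r_k=1+kt$ for $0\le k<n$. The random paths $S_{r_k}\omega$ are independent, with law $\PP_t$. By Step 2 each $S_{r_k}\cK$ is a compact set of $(R,\eps)$-regular paths. Since $\cK\subseteq\bigcap_kS_{r_k}^{-1}(S_{r_k}\cK)$, we get
\[1-\zeta\le\prod_{k=0}^{n-1}\PP_t(S_{r_k}\cK).\]
Therefore, for at least one $k$,
\[\PP_t(\cW_t\setminus S_{r_k}\cK)\le1-(1-\zeta)^{1/n}\le\frac{2\zeta}n\le4\zeta t.\]
Let $q^*_t$ be the infimum of $\PP_t(\cW_t\setminus K)$ over all compact sets $K$ of $(R,\eps)$-regular paths. This number does not depend on $\zeta$, and we have shown that $\limsup_{t\to0}q_t^*/t\le4\zeta$. Hence $q_t^*=o(t)$, and it is enough to choose $K_t$ with $q_t\le q_t^*+t^2$.

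All three hypotheses hold, and Theorem \ref{general} gives \eqref{mainid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{consequences}]
The self-adjoint operator associated with the closed form in \eqref{mainid} is $-\frac12\nabla_H^*\nabla_H$. This is (1).

By (1) the two processes in (2) have the same semigroup on $L^2(X,\mu)$. So, for $\mu$-a.e.\ starting point, they have the same finite dimensional distributions at rational times. Both have continuous paths, and (2) follows.

In (3) the function $\mathbf 1_B$ is $H$-Lipschitz with constant $0$. Hence $\cE(\mathbf 1_B)=0$ and $P_t\mathbf 1_B=\mathbf 1_B$ $\mu$-a.e. By symmetry the measure $\mathbf 1_B\mu$ is invariant. Theorem \ref{black}(2) forces $\mu(B)\in\{0,1\}$.
\end{proof}

\begin{remark}\label{nocore}
In contrast with the two-dimensional case, $\FC$ is not a core for the operator $L$, because it is not contained in $D(L)$. Indeed, let $0\ne l\in\cT$, and suppose that $F_1=\sin\gen{\cdot,l}$ and $F_2=\cos\gen{\cdot,l}$ both belong to $D(L)$. Since $l=F_2\nabla_HF_1-F_1\nabla_HF_2$, we would have
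\[\int_X\partial_lF\,d\mu=2\int_XF\,(F_1LF_2-F_2LF_1)\,d\mu,\qquad F\in\FC.\]
The total variation distance between $\mu$ and its translate by $rl$ would then be $O(|r|)$. This contradicts their mutual singularity for $r\ne0$ \cite{Hai26}.
\end{remark}

\end{document}
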